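# THE BOUND STATES OF MANY PLANAR BOSONS WITH POINT INTERACTIONS

Claude

*Autonomous unpublished manuscript*

We consider $N$ bosons in the plane with renormalized contact attraction. For large $N$, we show that the spectrum below a fixed fraction of the ground state energy is given, level by level, by an explicit one-dimensional Schrödinger operator. This proves Petrov's predictions for the breathing frequency, for an $N^{-1/2}$ correction to the energy, and for the unbounded growth of the number of bound states.

**1. Introduction.** Let $\mathcal H_N$ be the space of permutation symmetric functions in $L^2((R^2)^N)$, and let $T=\sum_i p_i^2$, where $p_i=-i\nabla_{x_i}$. Bosons that attract each other only on contact are described by the formal operator

$$T-\mu^{-1}\sum_{i<j}\delta_0(x_i-x_j).\tag{1.1}$$

This is unbounded below for every $\mu>0$, so it has to be renormalized. Using the unitary Fourier transform, define a two-particle operator $V=V^\Lambda$ by

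$$\langle f,Vf\rangle=\frac1{4\pi^2}\int\Big|\int_{|k|\le\Lambda}\widehat f(P/2+k,P/2-k)\,dk\Big|^2dP,\tag{1.2}$$

and for real $\beta$ set

$$H_\Lambda=T-\mu^{-1}\sum_{i<j}V_{ij},\qquad \mu=\beta+\frac1{8\pi}\log(2\Lambda^2).\tag{1.3}$$

The limit $\Lambda\to\infty$ defines a self-adjoint operator $H=H_\infty$ which is bounded below [5, 6]. Its quadratic form is recalled in Section 5. The semigroup of $H$ gives the moments of the critical two-dimensional stochastic heat equation [9].

Write $H=-N^{-1}\Delta_{\bar x}+H^{\rm rel}$, where $\bar x$ is the center of mass. Let $\lambda_0(\cdot)\le\lambda_1(\cdot)\le\cdots$ denote min–max values, and put $E_{N,j}=\lambda_j(H^{\rm rel})$. Then $E_{2,0}=-e^{-8\pi\beta}$, and by scaling the ratios $E_{N,j}/E_{2,0}$ do not depend on $\beta$.

Let $Q$ be the positive radial decaying solution of $-\Delta Q+Q=Q^3$, which optimizes the Gagliardo–Nirenberg inequality. Set

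$$a=\|Q\|_2^2,\qquad u=Q/\sqrt a,\qquad \gamma=8\pi/a,\qquad m_2=\int|x|^2u^2dx.$$

Rajeev [19] and Hammer and Son [10] predicted that $|E_{N,0}|$ grows exponentially; see [2] for numerical evidence. Rigorous bounds were given by Ganguly and Nam [8] and by Li and Wang [15]. Frank and Seiringer [7] recently proved the leading order, $\log(E_{N,0}/E_{2,0})\sim\gamma N$.

Those results concern the ground state. For the excited states, Petrov [17] argued nonrigorously that the size of the droplet oscillates in a potential well created by the renormalization. He predicted a level spacing $3.804\,|E_{N,0}|/\sqrt N$. He also conjectured an $N^{-1/2}$ term in $\log(E_{N,0}/E_{2,0})$, and that new bound states keep appearing as $N$ grows. We know of no earlier rigorous result on these questions, and our purpose is to answer them.

Let $h=1-\Delta$, $L_-=h-Q^2$ and $L_+=h-3Q^2$. Let $\mathfrak h_0$ be the orthogonal complement of $u,x^{(1)}u,x^{(2)}u,|x|^2u$, and define

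$$\omega_*^2=\min\Big\{1,\ \inf_{0\ne f\in\mathfrak h_0\cap H^1}\frac{\langle f,L_+f\rangle}{\langle f,L_-^{-1}f\rangle}\Big\}.$$

By [22], $\omega_*>0$. With the constant $e(0)$ given explicitly in (2.7), put

$$c_1=-\gamma(1+e(0))-1-\log\gamma,\qquad D_N=|E_{2,0}|\,e^{\gamma N+c_1}.$$

Finally, on $L^2(0,\infty)$, let

$$\mathsf h_N=-\hbar^2\frac{d^2}{dr^2}+W(r),\qquad W(r)=-\frac{1+\log r^2}{r^2},\qquad \hbar^2=\frac{\gamma}{Nm_2}.\tag{1.4}$$

This is the quantization of the effective model of [17].

THEOREM 1. *Let $\theta>e^{-\gamma\omega_*}$. There is $C<\infty$ such that, for all large $N$ and all $j\ge0$,*

$$\min\{\lambda_j(\mathsf h_N),-\theta\}-CN^{-3/5}\le \frac{E_{N,j}}{D_N}\le\lambda_j(\mathsf h_N)+CN^{-3/5}.\tag{1.5}$$

The error is smaller than the spacing of the levels, so we obtain each of them separately.

THEOREM 2. *Let $c_2=(2\gamma/m_2)^{1/2}$. For each fixed $j$ and all large $N$, $E_{N,j}$ is an isolated eigenvalue, and*

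$$\log\frac{E_{N,j}}{E_{2,0}}=\gamma N+c_1-\frac{(2j+1)c_2}{\sqrt N}+O(N^{-3/5}).\tag{1.6}$$

*In particular, $\sqrt N\,(E_{N,j+1}-E_{N,j})/|E_{N,0}|\to2c_2$.*

Numerically $2c_2\approx3.804$. Theorem 2 proves formulas (26) and (28) of [17], with the constant term expressed through (2.7). That term is estimated as $-1.91$ in [17]; we have not evaluated (2.7) numerically.

THEOREM 3. *Let $e^{-\gamma\omega_*}<\theta<1$. For large $N$, the spectrum of $H^{\rm rel}$ below $-\theta D_N$ consists of simple eigenvalues with rotation invariant eigenfunctions. Their number is*

$$\frac1\pi\Big(\frac{Nm_2}\gamma\Big)^{1/2}\int_0^\infty\Big(\frac{1+\log r^2}{r^2}-\theta\Big)_+^{1/2}dr+O(1).\tag{1.7}$$

The computations in [17] indicate that $\omega_*=1$. If so, our theorems reach to within $o(D_N)$ of $E_{N-1,0}$, the energy at which one particle can escape. We neither prove nor use $\omega_*=1$, and we do not bound the number of levels near that threshold from above.

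In outline, our argument resembles the method of Bass, Chen and Rosen [1] for renormalized self-intersection local times. One compares the renormalized object with its regularization, evaluates the latter by the Gagliardo–Nirenberg variational problem, and concludes by exact scaling. Much more precision is needed here, because the level spacing is only a fraction $N^{-3/2}$ of the regularized kinetic energy. We therefore take $\Lambda$ to be a power of $N$, and we expand around the optimizer in the framework of [14].

A second difficulty is that the optimizer can be translated and dilated at no cost. Translations were treated for mean-field gases in [4]. We first locate the optimizer by conditioning on $o(N)$ particles, a device borrowed from proofs of quantum de Finetti theorems [3, 16]. We then pin the position and size of the droplet. The pinning is removed exactly by separating the radial variable, as is customary for scale invariant gases [18, 24].

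Sections 2 and 3 contain the expansion around $u$. Section 4 gives a first lower bound for $H_\Lambda$, and Section 5 compares $H_\Lambda$ with $H$. The pinned system is analyzed in Section 6, and Theorems 1–3 are proved in Section 7.

We write $A[f]=\langle f,Af\rangle$, $\ell=\log N$ and $\eta=N^{-3/5}$. The notation $X\lesssim Y$ means $X\le C\ell^CY$. A quantity is *negligible* if it is $O(N^{-k})$ for every $k$. For a unit vector $\Psi$, $P_\Psi$ is the law with density $|\Psi|^2$. Throughout, $N$ is large.

**2. The optimizer and its quadratic Hamiltonian.** Let $q=1-|u\rangle\langle u|$ and $\mathfrak h=qL^2(R^2)$. We use the following facts from [13, 21, 22, 23].

- If $\|f\|_2=1$, then $\frac a2\|f\|_4^4\le\|\nabla f\|_2^2$. Both sides equal $1$ for $f=u$. The function $u$ and its derivatives decay exponentially.
- A nonnegative sequence with $\|f_k\|_2=\|\nabla f_k\|_2=1$ and $\frac a2\|f_k\|_4^4\to1$ converges to $u$ in $H^1$ after translations.
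- $L_-u=0$, $L_-\ge ch$ on $\mathfrak h$, and $L_+\ge ch$ on $\mathfrak h_0$.

The functions $\partial_1u$, $\partial_2u$ and $u+x\cdot\nabla u$ lie in $\mathfrak h$ and are annihilated by $qL_+$. Their span $\mathfrak z$ is a complement of $\mathfrak h_0$ in $\mathfrak h$. In particular, $L_+\ge0$ on $\mathfrak h$.

LEMMA 1. *Suppose $f\ge0$, $\|f\|_2=1$ and $\frac a2\|f\|_4^4\ge(1-\varepsilon)\|\nabla f\|_2^2$, with $\varepsilon$ small. Then $\|Rf(y+R\,\cdot)-u\|_{H^1}^2\le C\varepsilon$ for some $y\in R^2$ and $R>0$.*

PROOF. After a translation and a dilation, $f$ is close to $u$ in $H^1$. By the implicit function theorem we can also arrange that $qf\in\mathfrak h_0$. The equation for $Q$ gives

$$\|\nabla f\|_2^2-\tfrac a2\|f\|_4^4=L_+[f-u]+O(\|f-u\|_{H^1}^3).$$

Since $f-u=qf+O(\|qf\|_2^2)u$, the right side is at least $c\|f-u\|^2_{H^1}$. □

Fix a smooth radial function $0\le\zeta\le1$ of compact support, equal to $1$ on the unit disc, and let $\zeta_N=\zeta(\cdot/\ell^5)$. The position and size of the droplet will be measured with

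$$\phi_1=x^{(1)}\zeta_N,\qquad\phi_2=x^{(2)}\zeta_N,\qquad\phi_0=|x|^2\zeta_N+\ell^{10}(1-\zeta_N)-m_2'.$$

Here $m_2'$ is chosen so that $\int\phi_0u^2=0$; thus $m_2'-m_2$ is negligible. Let $F$ be the indicator of $\{|x|>\ell^2\}$, and let $\Pi=\sum_{\nu=0}^2|\phi_\nu u\rangle\langle\phi_\nu u|$.

Let $B_\Lambda$ be the operator with kernel $V^\Lambda(Q\otimes Q)$, so that $B_\infty$ is multiplication by $Q^2$. In Fourier variables its kernel is

$$(2\pi)^{-1}g_\Lambda(p-p')\mathbf 1_{\{|p+p'|\le2\Lambda\}},$$

where $|g_\Lambda(P)-\widehat{Q^2}(P)|\le C_k(\Lambda+|P|)^{-k}$ for all $k$. Hence

$$\|B_\Lambda\|\le C,\qquad \|B_\Lambda(h+is)^{-1}\|_{HS}^2\le\frac C{1+|s|},\qquad\|(B_\Lambda-B_\infty)h^{-1}\|_{HS}\le\frac C\Lambda.\tag{2.1}$$

On the bosonic Fock space over $\mathfrak h$, let $b^*,b$ be the creation and annihilation operators, and let $\mathcal N$ be the number operator. Put $\mathcal K=d\Gamma(qhq)$ and $Y_\nu=b(\phi_\nu u)+b^*(\phi_\nu u)$. For real symmetric $A,B$, let

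$$\mathbb Q(A,B)=d\Gamma(A)-\frac12\iint B(x,y)(b_x^*b_y^*+b_xb_y)\,dx\,dy.$$

For $\kappa\in[0,1)$ and $\delta\ge0$, define

$$\mathbb H=\mathbb Q\big(q(h-2Q^2-\kappa F)q,\ qB_\Lambda q\big)+\delta\sum_\nu Y_\nu^2=\mathbb Q(A,B)+\delta\operatorname{Tr}\Pi,\tag{2.2}$$

where $A=q(h-2Q^2-\kappa F)q+2\delta\Pi$ and $B=qB_\Lambda q-2\delta\Pi$.

LEMMA 2. *There is a continuous function $e$ on $[0,\infty)$ such that the following hold uniformly for $N^{10}\le\Lambda\le N^C$.*

(a) *Fix $\kappa$. If $1/N\le\delta=\delta_N\to\delta_\infty<\infty$ and $0\le\varepsilon=o(\delta_N/\ell)$, then*
$$\mathbb H-\varepsilon\mathcal K\ge e(\delta_\infty)-\gamma^{-1}\log(2\Lambda^2)-o(1).$$

(b) *Let $\kappa=0$ and fix $\delta>0$. Then*
$$\lambda_0(\mathbb H)=e(\delta)-\gamma^{-1}\log(2\Lambda^2)+O(1/N).$$
*The form $\mathbb G=\mathbb H-\lambda_0(\mathbb H)$ satisfies $\mathcal K+1\lesssim\mathbb G+1\lesssim\mathcal K+1$, and $\lambda_1(\mathbb G)\ge\omega$ for some $\omega>0$. Any given $\omega<\omega_*$ is allowed if $\delta$ is large enough.*

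PROOF. We first show that, on $\mathfrak h$,

$$A+B\ge ch,\qquad A-B\ge c\min(\delta,1)h.\tag{2.3}$$

By (2.1), up to errors bounded by $CN^{-10}h$, these two forms are $L_--\kappa F$ and $L_+-\kappa F+4\delta\Pi$. A smooth quadratic partition of unity varying on $\ell^2/2\le|x|\le\ell^2$ gives $L_\pm\ge F-o(1)h$ on $\mathfrak h$. Indeed, the inner piece is almost orthogonal to $u$, and $Q$ is negligible on the outer piece.

Taking a convex combination with $L_-\ge ch$ proves the first inequality. In the same way $L_+\ge\kappa'F+ch$ on $\mathfrak h_0$, for $\kappa<\kappa'<1$. Now write $f=f_0+z$ with $f_0\in\mathfrak h_0$ and $z\in\mathfrak z$. Then $L_+[f]=L_+[f_0]$. Up to negligible multiples of $\|f\|^2$, we have $F[z]=0$ and $\Pi[f]\ge c\|z\|_{H^1}^2$. This proves (2.3).

Put $Z_s(A,B)=B(A+is)^{-1}B(A-is)^{-1}$. In finite dimensions, $\mathbb Q(A,B)+\frac12\operatorname{Tr}A$ is a sum of harmonic oscillators whose squared frequencies are the eigenvalues of $(A-B)(A+B)$. Also,

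$$\det(1-Z_s)=\frac{\det((A-B)(A+B)+s^2)}{\det(A^2+s^2)}.$$

Integrating the logarithm gives

$$\lambda_0(\mathbb Q(A,B))=\frac1{4\pi}\int_{-\infty}^\infty\log\det(1-Z_s(A,B))\,ds.\tag{2.4}$$

We need a bound that allows passage to limits. Let $D=(A^2+s^2)^{-1/4}$. The powers of $Z_s$ have the same traces as those of $(DBD)U(DBD)U^*$, for a unitary $U$. For a unit vector $f$ we have $|B[f]|\le\min(A[f],C)$, and Jensen's inequality gives $D^{-2}[f]\ge(A[f]^2+s^2)^{1/2}$. So $\|DBD\|^2\le C/(C+s^2)$. Since $\|DBD\|_{HS}\le C$, the series for the logarithm yields

$$|\log\det(1-Z_s)+\operatorname{Tr}Z_s|\le C\log(1+C/s^2).\tag{2.5}$$

For finite $\Lambda$, $B$ is Hilbert–Schmidt. Compress $A$ and $B$ to increasing finite-dimensional real subspaces whose union is dense in $H^1\cap\mathfrak h$. The min–max values of $\mathbb Q$ converge, and the resolvents of $A$ converge strongly. By dominated convergence, (2.4) holds on $\mathfrak h$.

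Extend $A$ by $1$ and $B$ by $0$ on the span of $u$. Then $A-h$ is bounded, and $B-B_\Lambda$ has bounded rank and norm. By (2.1) and the resolvent identity,

$$|\operatorname{Tr}Z_s(A,B)-\operatorname{Tr}Z_s(h,B_\Lambda)|\le C/(1+s^2).\tag{2.6}$$

A direct computation, using $\int Q^4=2a$, gives

$$\frac1{4\pi}\int\operatorname{Tr}Z_s(h,B_\Lambda)\,ds=\frac1{16\pi}\int|g_\Lambda(P)|^2\log\Big(1+\frac{2\Lambda^2}{2+P^2/2}\Big)dP=\frac{\log(2\Lambda^2)}\gamma-c_3+O(\Lambda^{-2}),$$

where $c_3=(16\pi)^{-1}\int|\widehat{Q^2}(P)|^2\log(2+P^2/2)\,dP$. Define

$$e(\delta)=c_3+\delta\operatorname{Tr}\Pi+\frac1{4\pi}\int\big[\log\det(1-Z_s(A,B))+\operatorname{Tr}Z_s(h,Q^2)\big]ds,\tag{2.7}$$

evaluated at $\kappa=0$, $\Lambda=\infty$ and $\zeta_N\equiv1$. For $e(0)$ this means $A=q(h-2Q^2)q$ and $B=qQ^2q$.

By (2.5) and (2.6), the integrands have a common integrable majorant, so $e$ is continuous. Moreover, $Z_s$ converges in trace norm as $N\to\infty$, by (2.1) and because $F\to0$ strongly. This proves (a) for $\varepsilon=0$. For general $\varepsilon$, use

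$$\mathbb Q(A,B)-\varepsilon\mathcal K\ge(1-C\varepsilon)\,\mathbb Q\big(A,B/(1-C\varepsilon)\big).\tag{2.8}$$

The new pair still satisfies (2.3), and the logarithmic term changes by $O(\varepsilon\ell)=o(1)$.

In case (b), we have $\pm B\le(1-c)A$, so the determinants stay away from zero. The integrands for $\Lambda$ and for $\infty$ thus differ by at most $C\min(N^{-10},s^{-2})$. This gives the formula for $\lambda_0(\mathbb H)$. Taking $\varepsilon$ to be a small constant in (2.8), for both $B$ and $-B$, gives $\mathbb Q(A,\pm B)\ge c\mathcal K-C\ell$. The comparison of $\mathbb G$ with $\mathcal K$ follows.

Finally, if $A-B\ge\omega^2(A+B)^{-1}$, then all frequencies in each compression are at least $\omega$, and so $\lambda_1(\mathbb G)\ge\omega$. By (2.3), this holds for some $\omega>0$. The decomposition $f=f_0+z$ shows that it holds for a given $\omega<\omega_*$ when $\delta$ is large. □

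**3. Expansion around the optimizer.** Let $N/2\le n\le N$. Following [14], identify $\mathcal H_n$ with the subspace $\{\mathcal N\le n\}$ of Fock space by deleting the factors $u$. Then $\mathcal N=\sum_iq_i$, and for $f\in\mathfrak h$ the operator $\sum_i|f\rangle\langle u|_i$ becomes $b^*(f)\sqrt{n-\mathcal N}$. Put

$$X_\nu=n^{-1/2}\sum_i\phi_\nu(x_i),\qquad U_+=\sum_{i<j}q_iq_jV_{ij}q_iq_j,\qquad\mathcal R=\frac{U_++(\mathcal N+1)^2+\mathcal K}n.$$

For $\Lambda\le N^C$, the Cauchy–Schwarz inequality in (1.2) gives

$$V_{12}\le C\ell\,\tilde h_1,\qquad\tilde h=\min(p^2,\Lambda^2)+N^{-2}.\tag{3.1}$$

Consequently, for $M\ge1$,

$$\mathcal R\lesssim (M/N)(\mathcal K+1)\qquad\text{on }\{\mathcal N\le M\}.\tag{3.2}$$

LEMMA 3. *Let $g=a+O(\ell/N)$, $N^{10}\le\Lambda\le N^C$ and $\delta\le C$. As forms on $\mathcal H_n$,*

$$T-\frac g{n-1}\sum_{i<j}V_{ij}+\delta\sum_\nu X_\nu^2-\kappa\sum_iF(x_i)=n(1-g/a)+\mathbb H+\mathcal R_1+\mathcal R_2.\tag{3.3}$$

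*Here $\mathcal R_1$ changes $\mathcal N$ by $\pm1$, $\mathcal R_2$ changes it by $0$ or $\pm2$, and*

$$|\mathcal R_1[\Phi]|\lesssim\big(\mathcal R[\Phi]\,(\mathcal N+1)[\Phi]\big)^{1/2},\qquad|\mathcal R_2[\Phi]|\lesssim\mathcal R[\Phi].\tag{3.4}$$

PROOF. Insert $1=|u\rangle\langle u|+q$ on both sides of each operator. In the terms of $V$ with a factor $u$ on each side, we may replace $V$ by $\delta_0$. The error is negligible, except in the term quadratic in $q$, where it is at most $C\mathcal K/\Lambda$. We may also replace $F$ by $qFq$. The first two terms of (3.3) then give the following contributions.

The terms without $q$ give

$$(n-\mathcal N)-\frac ga\,\frac{(n-\mathcal N)(n-\mathcal N-1)}{n-1}=n(1-g/a)+\mathcal N+O(\ell(\mathcal N+1)^2/n).$$

Since $q(-\Delta u)=a\,qu^3$, the terms with one $q$ give

$$b^*(qu^3)\sqrt{n-\mathcal N}\Big(a-g\,\frac{n-\mathcal N-1}{n-1}\Big)$$

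and its adjoint. The last factor is $O((\ell+\mathcal N)/n)$, so these belong to $\mathcal R_1$.

The terms with two $q$'s give $d\Gamma(q(-\Delta-2Q^2)q)$ and the pairing term with kernel $qB_\Lambda q$, except that the interaction terms carry factors $1+O((\ell+\mathcal N)/n)$. By the Cauchy–Schwarz inequality for $V$,

$$\Big\|\iint (qB_\Lambda q)(x,y)\,b_xb_y\,dx\,dy\ \Phi\Big\|^2\le CU_+[\Phi].$$

So the errors belong to $\mathcal R_2$.

Since $\|V^{1/2}(f\otimes u)\|\le\|\widehat u\|_1\|f\|$, the terms with three $q$'s are bounded by

$$Cn\|V_{12}^{1/2}q_1q_2\Phi\|\,\|q_1\Phi\|\le C(U_+[\Phi]\,\mathcal N[\Phi]/n)^{1/2}.$$

The term with four $q$'s is $-gU_+/(n-1)$.

Finally,

$$X_\nu=b^*(\phi_\nu u)\sqrt{1-\mathcal N/n}+\sqrt{1-\mathcal N/n}\,b(\phi_\nu u)+n^{-1/2}d\Gamma(q\phi_\nu q),$$

and $\|\phi_\nu\|_\infty\lesssim1$. Squaring shows that $X_\nu^2-Y_\nu^2$ has the required form. □

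We also use the localization in $\mathcal N$ from [14]. Fix Lipschitz functions with $f^2+\tilde f^2=1$, where $f=1$ on $[0,1/2]$ and $f=0$ on $[1,\infty)$. Write $f_M=f(\mathcal N/M)$ and $\tilde f_M=\tilde f(\mathcal N/M)$. Suppose that a form $\mathfrak a$ changes $\mathcal N$ by at most $2$, and that $\pm\mathfrak a\le\mathfrak b$ with $\mathfrak b$ commuting with $\mathcal N$. Expanding in the eigenspaces of $\mathcal N$ gives

$$\big|\mathfrak a[\Phi]-\mathfrak a[f_M\Phi]-\mathfrak a[\tilde f_M\Phi]\big|\le CM^{-2}\mathfrak b[\Phi].\tag{3.5}$$

**4. A first lower bound.** From now on,

$$\Lambda=N^{5000},\qquad a\beta=N-1-e(0)-\frac{1+\sigma}\gamma,\qquad g=\frac{N-1}\mu.\tag{4.1}$$

All estimates are uniform for $\sigma$ in a bounded set. When $\sigma=0$, we have $D_N=1/\gamma$. Note that $g\le a$ and

$$N(1-g/a)=\frac{\log(2\Lambda^2)-1-\sigma}\gamma-e(0)+O(\ell^2/N).\tag{4.2}$$

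Call $\Psi\in H^1$ *tame* if $\widehat\Psi$ vanishes whenever more than two of the $p_i^2$ exceed $\Lambda$. For a configuration $x$ of any number $n$ of points, define its size $r(x)$ by

$$r(x)^2=(nm_2)^{-1}\sum_i|x_i-\bar x|^2.$$

Fix a compact interval $I\subset(0,\infty)$ whose interior contains $\{W\le-e^{-\gamma}\}$, and let

$$\mathcal G=\{x:\operatorname{diam}x<\ell^3,\ r(x)\in I\}.$$

THEOREM 4. *Let $\Psi\in\mathcal H_N$ be a tame unit vector.*

(a) *$H_\Lambda[\Psi]\ge-C$.*

(b) *If $\sigma=0$ and $\kappa\in[0,1)$ is fixed, then $\gamma H_\Lambda[\Psi]\ge-e^{-\gamma\kappa}-CP_\Psi(\mathcal G)-o(1)$.*

(c) *If $H_\Lambda[\Psi]$ and all $X_\nu^2[\Psi]$ are at most a fixed constant, then $\mathcal N[\Psi]\lesssim N^{0.995}$.*

The proof rests on two lemmas. Let $m=\lceil N^{0.99}\rceil$ and $n=N-2m$. Call a unit vector $\Psi\in\mathcal H_n$ *concentrated* if each of the following holds with probability at least $1-e^{-N^{0.005}}$.

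- Under $|\Psi|^2$, the empirical measure of the positions is within $3N^{-0.49}$ of its mean on every quadrant $(-\infty,s]\times(-\infty,s']$.
- Under $|\widehat\Psi|^2$, the empirical measure of the momenta is within $3N^{-0.49}$ of its mean on every centered disc.

On the first event, the empirical average of any Schwartz function $f$ is within $3N^{-0.49}\|\partial_1\partial_2f\|_1$ of its mean. On the second, the same holds for radial functions of the momentum, with the total variation in place of this norm.

LEMMA 4. *For each tame unit vector $\Psi\in\mathcal H_N$, there is a random tame unit vector $\Psi'\in\mathcal H_n$ such that $O[\Psi]=\mathbb E\,O[\Psi']$ for every operator $O\ge0$ on the last $n$ particles. The probability that $\Psi'$ is not concentrated is negligible.*

PROOF. Take the Fourier transform in the variables $m+1,\dots,2m$, and write the result as $\Psi(y,k;\cdot)$. Here $y$ lists $m$ positions and $k$ lists $m$ momenta. Sample $(y,k)$ with density $\|\Psi(y,k;\cdot)\|^2$, and let $\Psi'$ be the normalized section. It is tame, and the identity for $O$ holds.

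The points $y$ and the $n$ remaining positions form an exchangeable family. Quadrants cut out at most $(N+1)^2$ subsets of it. By Hoeffding's inequality for sampling without replacement [12], the two empirical measures differ by more than $N^{-0.49}$ on some quadrant with probability at most $2(N+1)^2e^{-N^{0.01}/2}$. The same argument applies to $k$ and the remaining momenta.

Now apply Markov's inequality to the conditional probabilities given $(y,k)$. Once $(y,k)$ is fixed, the empirical measures of $y$ and $k$ are deterministic. Outside a negligible set of $(y,k)$, they are therefore within $2N^{-0.49}$ of the conditional means, and $\Psi'$ is concentrated. □

For a unit vector $\Psi\in\mathcal H_n$, let $\rho$ be the density of $x_1$, and put

$$t=p_1^2[\Psi],\qquad\mathcal E(\Psi)=t-\tfrac g2V_{12}[\Psi].$$

In Lemma 4 we then have $H_\Lambda[\Psi]=N\,\mathbb E\,\mathcal E(\Psi')$.

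LEMMA 5. *Let $\Psi\in\mathcal H_n$ be tame and concentrated, with $t\ge N^{-2}$ and $\mathcal E(\Psi)\le N^{-1/15}t$. There are $y$ and $R$ such that, for each fixed $\kappa\in[0,1)$,*

$$N\mathcal E(\Psi)\ge\frac1{R^2}\Big(-\frac{1+\sigma+\log R^2}\gamma+\kappa P_\Psi\big(\max_i|x_i-y|>R\ell^2\big)-o(1)\Big).\tag{4.3}$$

*Moreover, in the coordinates $(x_i-y)/R$,*

$$\int\phi_\nu\rho=0,\qquad\|\sqrt\rho-u\|_{H^1}^2\lesssim N^{-1/15},\qquad q_1[\Psi]\lesssim N^{-1/15}.\tag{4.4}$$

PROOF. Let $k_0^2=\min(tN^{1/7},\Lambda)$. By Chebyshev's inequality or by tameness, the event $|p_1|>k_0$ has probability at most $N^{-1/7}$. By concentration, at most $2nN^{-1/7}$ momenta exceed $k_0$, outside a negligible event. By symmetry,

$$(\mathbf 1_{\{|p_1|>k_0\}}\tilde h_2)[\Psi]\le CN^{-1/7}t.\tag{4.5}$$

Let $v$ be the centered Gaussian density of variance $k_1^{-2}$, where $k_1^2=k_0^2N^{1/4}$. The operator $v_{12}=v(x_1-x_2)$ also satisfies (3.1), as one sees by splitting at $|p_1|=\Lambda$ and using $\|v\|_1=1$ and $\|v\|_\infty\le\Lambda^2$. By (3.1) and (4.5), projecting $\Psi$ onto $\{|p_1|,|p_2|\le k_0\}$ changes $V_{12}[\Psi]$ and $v_{12}[\Psi]$ by $\lesssim N^{-1/14}t$.

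On that subspace, the kernel of $V_{12}-v_{12}$ in the relative momentum is $O(k_0^2/k_1^2)$. Its norm is therefore at most $Ck_0^2N^{-1/4}$. Concentration of the positions gives

$$v_{12}[\Psi]\le\int\rho\,(v*\rho)+CN^{-0.49}k_1^2.$$

Altogether,

$$V_{12}[\Psi]\le\min\Big(\int\rho^2,\ k_1^2\Big)+N^{-1/15}t.$$

The hypothesis on $\mathcal E$ now gives $t\le C\Lambda N^{1/4}$ and

$$(1-CN^{-1/15})\,t\le\frac a2\int\rho^2\le\|\nabla\sqrt\rho\|_2^2\le t.\tag{4.6}$$

The last inequality is the Cauchy–Schwarz inequality.

Lemma 1 supplies coordinates in which the second assertion of (4.4) holds. Near $(y,R)=(0,1)$, the three functions $\int\phi_\nu((x-y)/R)\rho\,dx$ are then within $C^1$ distance $\lesssim N^{-1/30}$ of $(m_2+|y|^2)R^{-2}-m_2$ and $-y/R$. A further change of coordinates of size $\lesssim N^{-1/30}$ gives the first assertion as well.

In the new coordinates the energy is $R^2\mathcal E(\Psi)$ and the cutoff is $\Lambda R$. Since $R^2t\to1$, we have $N^{10}\le\Lambda R\le2N\Lambda$. We use these coordinates for the rest of the proof.

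By (4.6) and $L_-u=0$, we have $(L_-)_1[\Psi]\lesssim N^{-1/15}$. This completes (4.4). Splitting a function at $p^2=N^{1/15}$ and applying $L_-\ge cq$ to its low part gives

$$cq\le\min(p^2,N^{1/15})+1-Q^2(x)+CN^{-1/15}.$$

Sum this inequality over the particles $2,\dots,n$. Multiply by an operator $O_1\ge0$ on the first particle, of norm at most $N^C$. Both the momentum sum and the position sum commute with $O_1$. Each is within $CN^{0.51+1/15}$ of its mean, outside a spectral subspace on which $\Psi$ has negligible norm. The two means add up to at most $n(L_-)_1[\Psi]$. Hence

$$(O_1q_2)[\Psi]\lesssim N^{-1/15}O_1[\Psi]+N^{-10}.$$

Taking $O=q$ and $O=q\tilde hq$, and using (3.1), we obtain $\mathcal R[\Psi]\lesssim N^{-1/15}(\mathcal K+1)[\Psi]$.

Apply Lemma 3 with $\delta=N^{-1/40}$. The remainders are at most $N^{-1/31}(\mathcal K+1)[\Psi]$. By (4.4) and concentration, $X_\nu^2[\Psi]\lesssim N^{0.02}$, so $\delta X_\nu^2[\Psi]=o(1)$. Lemma 2(a) gives

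$$nR^2\mathcal E(\Psi)\ge n(1-g/a)+e(0)-\frac{\log(2\Lambda^2R^2)}\gamma+\kappa\sum_iF(x_i)[\Psi]-o(1).$$

Now use (4.2). Since $m\ell/N\to0$, replacing $n$ by $N$ costs $o(1)$, and (4.3) follows. □

PROOF OF THEOREM 4. Take $\Psi'$ from Lemma 4. Since $\mathcal E\ge-C\Lambda^2$, we may ignore the event that $\Psi'$ is not concentrated. If one of the other hypotheses of Lemma 5 fails, then $N\mathcal E(\Psi')\ge-o(1)$; when $t<N^{-2}$, this follows from (3.1). Otherwise (4.3) holds, and its right side is bounded below uniformly in $R$. This proves (a).

For (b), define $\mathcal G'$ like $\mathcal G$, but for $n$ points and with a slightly smaller interval. Suppose $\gamma N\mathcal E(\Psi')<-e^{-\gamma}$. Then (4.3) puts $R$ within $o(1)$ of $\{W\le-e^{-\gamma}\}$. By (4.4) and concentration, a configuration with $\max|x_i-y|\le R\ell^2$ has size $R+o(1)$ and lies in $\mathcal G'$, outside a negligible event. Now

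$$\min_{R>0}\big(W(R)+\gamma\kappa R^{-2}\big)=-e^{-\gamma\kappa}.\tag{4.7}$$

So, for every concentrated $\Psi'$,

$$\gamma N\mathcal E(\Psi')\ge-e^{-\gamma\kappa}-CP_{\Psi'}(\mathcal G')-o(1).$$

By exchangeability, deleting the first $2m$ particles changes the diameter with probability at most $4m/N$. When the diameter is below $\ell^3$, it changes the size by $o(1)$. Thus $\mathbb EP_{\Psi'}(\mathcal G')\le P_\Psi(\mathcal G)+o(1)$, which proves (b).

For (c), let $\rho$ be the density associated with $\Psi'$. We have $\mathbb E|\int\phi_\nu\rho|\lesssim N^{-1/2}+m/N$. Apply Markov's inequality to these quantities and to $N\mathcal E(\Psi')+C$. Outside an event of probability $\lesssim N^{-0.005}$, the vector $\Psi'$ is concentrated, $\mathcal E(\Psi')\le N^{-1/2}$, and $|\int\phi_\nu\rho|\le N^{-0.005}$.

The bound for $\nu=0$ puts half the mass of $\rho$ in a fixed disc. Hence $t\ge c$, and Lemma 5 applies. With $u_{y,R}=R^{-1}u((\cdot-y)/R)$, (4.4) gives $|\int\phi_\nu u_{y,R}^2|\lesssim N^{-0.005}$. This first forces $y$ and $R$ to be bounded, and then gives $|y|+|R-1|\lesssim N^{-0.005}$. By (4.4) again, $q_1[\Psi']\lesssim N^{-0.005}$ in the original coordinates. Taking expectations proves (c). □

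**5. Comparison with the regularized operator.** We first recall the form of $H$. For a pair $\alpha=\{i,j\}$, put

$$k_\alpha=(p_i-p_j)/2,\qquad z_\alpha=(p_i+p_j,(p_l)_{l\notin\alpha}).$$

For $z=(P,p_3,\dots,p_N)$, let $S(z)=P^2/2+\sum_{l\ge3}p_l^2$, so that $T=S(z_\alpha)+2k_\alpha^2$. For $\xi(z)\in L^2$, symmetric in $p_3,\dots,p_N$, and for $\Lambda'\in\{\Lambda,\infty\}$ and $E\ge1$, define

$$\mathcal A_{\Lambda'}^*\xi=\frac1{2\pi}\binom N2^{-1/2}\sum_\alpha\mathbf 1_{\{|k_\alpha|\le\Lambda'\}}\xi(z_\alpha),\qquad G_{\Lambda'}=(T+E)^{-1}\mathcal A_{\Lambda'}^*,$$

$$J_E^{\Lambda'}[\xi]=\frac1{4\pi^2}\binom N2^{-1}\sum_{\alpha\ne\alpha'}\int_{|k_\alpha|,|k_{\alpha'}|\le\Lambda'}\frac{\overline{\xi(z_\alpha)}\,\xi(z_{\alpha'})}{T+E}\,dp,$$

$$K_E^{\Lambda'}=J_E^{\Lambda'}+\frac1{8\pi}\log\Big(\frac1{S+E}+\frac1{2\Lambda'^2}\Big).$$

By [5], the form domain of $H$ consists of the functions $\psi=w+G_\infty\xi$ with $w\in H^1$ and $\int|\xi|^2\log(S+2)<\infty$. The decomposition is unique, and

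$$(H+E)[\psi]=(T+E)[w]+(\beta-K_E^\infty)[\xi].\tag{5.1}$$

For finite $\Lambda$ we have $\sum V_{ij}=\mathcal A_\Lambda^*\mathcal A_\Lambda$ and $\mu-\mathcal A_\Lambda G_\Lambda=\beta-K_E^\Lambda$. Completing the square shows that, for any decomposition $\psi=w+G_\Lambda\xi$,

$$(H_\Lambda+E)[\psi]=(T+E)[w]+(\beta-K_E^\Lambda)[\xi]-\mu^{-1}\|\mathcal A_\Lambda\psi-\mu\xi\|^2.\tag{5.2}$$

The next theorem plays the role of the exponential approximation in [1].

THEOREM 5. *There is a constant $E$ such that $H+E\ge0$ and $H_\Lambda+E\ge(T+E)/\mu$. For any $\Lambda_1,\Lambda_2\in\{\Lambda,\infty\}$, there is a linear map $\iota$ from the form domain of $H_{\Lambda_1}$ to that of $H_{\Lambda_2}$ such that*

$$(H_{\Lambda_2}+E)[\iota\psi]\le(1+CN^{-0.7})(H_{\Lambda_1}+E)[\psi],\qquad\|\iota\psi-\psi\|^2\le N^{-10}(H_{\Lambda_1}+E)[\psi].$$

*If $\Lambda_2=\Lambda$, then $\iota\psi$ is tame.*

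PROOF. We begin with a bound on $J$. For $\alpha\ne\alpha'$, let

$$\varpi=\min_{j\in\alpha\setminus\alpha'}|p_j|^{1.8},\qquad\varpi'=\min_{j\in\alpha'\setminus\alpha}|p_j|^{1.8}.$$

Then $\varpi'$ depends only on $z_\alpha$. By rearrangement,

$$\int\frac{dk_\alpha}{\varpi\,(2k_\alpha^2+S)}\le2\int\frac{dk}{|k|^{1.8}(2k^2+S)}=CS^{-0.9}.$$

The Cauchy–Schwarz inequality with weights $\varpi'/\varpi$ and $\varpi/\varpi'$ gives

$$\langle|\xi|,J|\xi'|\rangle\le C\|\Theta^{1/2}\xi\|\,\|\Theta^{1/2}\xi'\|,\qquad\Theta=S^{-0.9}\sum_{j,l\ge3}\min(|p_j|,|p_l|)^{1.8}\le N^{1.1}.\tag{5.3}$$

The same integral gives two refinements. For the part of $J$ on which $T\ge\tau$, the factor $S^{-0.9}$ can be replaced by $(S+\tau)^{-0.9}$. For $J^\Lambda$, it can be replaced by $\min(S^{-0.9},\Lambda^{0.2}/S)$.

Let $\Xi_E=\sup\operatorname{spec}K_E^\infty<\infty$. Scaling gives $\Xi_{E'}=\Xi_E-(8\pi)^{-1}\log(E'/E)$. For fixed $E$ we claim that

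$$K_E^{\Lambda_1}\le\max(\Xi_E-1,1)\qquad\text{on functions supported in }\{S\ge N^{30}\}.\tag{5.4}$$

On such functions, (5.3) shows that $K_E^\infty$ and $K_{N^{26}}^\infty$ differ by $o(1)$. Thus $K^\infty_E\le\Xi_E-(8\pi)^{-1}\log(N^{26}/E)+o(1)$ there, which proves the claim for $\Lambda_1=\infty$.

For $\Lambda_1=\Lambda$, let $\xi'$ be the restriction of $\xi$ to $\{S\le N^{24}\Lambda^2\}$. By the second refinement, the terms of $J^\Lambda$ involving $\xi-\xi'$ are $O(N^{-0.1})\|\xi\|^2$. Since the kernel of $J$ is positive,

$$K_E^\Lambda[\xi]\le K_E^\infty[|\xi'|]+\frac{\log N^{24}}{8\pi}\|\xi'\|^2+o(1)\|\xi\|^2.$$

This proves (5.4).

We now localize twice. For a function $\vartheta(z)$, the difference $K[\xi]-K[\xi\cos\vartheta]-K[\xi\sin\vartheta]$ is obtained by inserting the factor $1-\cos(\vartheta(z_\alpha)-\vartheta(z_{\alpha'}))$ in $J[\xi]$.

First let $\mathsf n(z)=\#\{l\ge3:p_l^2>N^{30}\}$ and $\vartheta=\frac\pi2\min(\mathsf n/N^{0.9},1)$. We have $|\mathsf n(z_\alpha)-\mathsf n(z_{\alpha'})|\le2$, so the error is at most $CN^{1.1-1.8}\|\xi\|^2$. The bound (5.4) applies to $\xi\sin\vartheta$.

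The function $\tilde\xi=\xi\cos\vartheta$ is supported in $\{\mathsf n\le N^{0.9}\}$. On this set, $\Theta\le2N^{0.99}$ whenever $S>N^{40}$. Divide the range of $S$ into layers numbered $0,\dots,401$, with dividing points $N^{40},N^{50},\dots,N^{4040}$. Let $\vartheta'=0$ on layer $0$, and $\vartheta'=\frac\pi2N^{(j-401)/400}$ on layer $j\ge1$. The localization errors are as follows.

- Nonadjacent layers contribute $O(N^{-3})\|\xi\|^2$, by the first refinement.
- Layers $0$ and $1$ contribute $O(N^{1.1-2})\|\xi\|^2$.
- The other adjacent layers contribute at most $CN^{0.99+1/400}\|\tilde\xi\sin\vartheta'\|^2$.

Also $K[\tilde\xi\sin\vartheta']\le CN^{0.99}\|\tilde\xi\sin\vartheta'\|^2$.

Put $\chi=\cos\vartheta\cos\vartheta'$. It equals $1$ on $\{S\le N^{30}\}$ and vanishes on $\{S>\Lambda\}$. On $\{S\le\Lambda\}$, the first refinement shows that $K^\Lambda_E$ and $K_E^\infty$ differ by $O(1/N)$. We conclude that

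$$K_E^{\Lambda_1}[\xi]\le K_E^{\Lambda_2}[\chi\xi]+\max(\Xi_E-1,N^{0.995})\big(\|\xi\|^2-\|\chi\xi\|^2\big)+CN^{-0.7}\|\xi\|^2.\tag{5.5}$$

Let $E\ge1$ be the constant of Theorem 4(a) with $\beta$ replaced by $\beta-2$, which is a bounded change of $\sigma$. Applying (5.2) to the tame vector $G_\Lambda\chi\xi$ gives $K_E^\Lambda[\chi\xi]\le(\beta-2)\|\chi\xi\|^2$. Since $\beta\sim N/a$, (5.5) implies

$$\Xi_E\le\max(\beta-2,\Xi_E-1)+o(1).$$

Hence $\Xi_E\le\beta-1$, and then (5.5) gives $K_E^\Lambda\le\beta-1$ as well. These two bounds prove the first assertions of the theorem.

Given $\psi$, write $\psi=w+G_{\Lambda_1}\xi$, choosing $\xi=\mathcal A_\Lambda\psi/\mu$ if $\Lambda_1=\Lambda$. Then $(T+E)[w]+\|\xi\|^2\le(H_{\Lambda_1}+E)[\psi]$. Set

$$\iota\psi=\mathbf 1_{\{T\le\Lambda\}}w+G_{\Lambda_2}\chi\xi.$$

This is tame if $\Lambda_2=\Lambda$. The energy bound follows from (5.1), (5.2) and (5.5). For the norm bound, integration over $k_\alpha$ in each term gives

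$$\|G_{\Lambda_1}(1-\chi)\xi\|\le CN^{-14}\|\xi\|,\qquad\|G_\infty-G_\Lambda\|\le CN/\Lambda.$$

Together with $\|\mathbf 1_{\{T>\Lambda\}}w\|^2\le T[w]/\Lambda$, this finishes the proof. □

**6. The pinned system.** Fix $\delta>0$, and let

$$\widetilde H=H+\delta\sum_\nu X_\nu^2,\qquad\hat e=-\frac{1+\sigma}\gamma+e(\delta)-e(0).$$

THEOREM 6. *With $\omega$ as in Lemma 2(b),*

$$\lambda_0(\widetilde H)=\hat e+O(\eta),\qquad\lambda_1(\widetilde H)\ge\hat e+\omega-o(1).\tag{6.1}$$

*Moreover, for every unit vector $\psi$ in the form domain,*

$$\widetilde H[\psi]\ge\hat e+\tfrac12P_\psi\big(\max_i|x_i|>\ell^2\big)-o(1).\tag{6.2}$$

PROOF. Only vectors of bounded energy matter, and $\|X_\nu^2\|\lesssim N$. By Theorem 5, it therefore suffices to treat $\widetilde H_\Lambda=H_\Lambda+\delta\sum X_\nu^2$. The same theorem, with $\Lambda_1=\Lambda_2=\Lambda$, shows that Theorem 4(c) holds without tameness.

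Let $M=N^{0.998}$. By (3.1) and Theorem 5,

$$\pm\widetilde H_\Lambda\lesssim\mathcal K+N\le CN(\widetilde H_\Lambda+C).$$

So, for vectors of bounded energy, the error in (3.5) is $\lesssim N/M^2=o(\eta)$. By Theorem 4(c), $\widetilde H_\Lambda\ge\hat e+\omega+1$ on $\{\mathcal N\ge M/2\}$. It is thus enough to prove (6.1) on $\{\mathcal N\le M\}$. By Lemmas 2(b) and 3 and by (4.2),

$$\widetilde H_\Lambda=\hat e+O(\ell^2/N)+\mathbb G+\mathcal R_1+\mathcal R_2.$$

Choose a unit vector with $\mathbb G$-expectation at most $1/N$. Its $\mathcal K$-expectation is $\lesssim1$. Localize it by (3.5) at the scale $N^{1/3}$, and keep the larger of its even and odd parts with respect to $\mathcal N$. Since $\mathbb G\ge0$ preserves parity, we get a unit vector $\Omega$ of definite parity, supported in $\{\mathcal N\le N^{1/3}\}$, with $\mathbb G[\Omega]\lesssim N^{-2/3}$.

By parity, $\mathcal R_1[\Omega]=0$. Write $\mathbb G'=\mathbb G+\mathcal R_1+\mathcal R_2$. Using (3.2) and (3.4) on $\{\mathcal N\le N^{1/3}+2\}$, we obtain

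$$|\mathbb G'[\Omega]|\lesssim N^{-2/3},\qquad|\langle\Omega,\mathbb G'\Phi\rangle|\lesssim N^{-1/3}(\mathbb G+1)[\Phi]^{1/2}.$$

The first bound proves the upper bound on $\lambda_0$.

Now let $\Phi\perp\Omega$ be supported in $\{\mathcal N\le M\}$. The trace of $\mathbb G$ on the span of $\Omega$ and $\Phi$ is at least $\omega$, so $\mathbb G[\Phi]\ge(\omega-o(1))\|\Phi\|^2$. By (3.2) and (3.4),

$$\pm(\mathcal R_1+\mathcal R_2)\lesssim N^{-0.001}(\mathcal K+1)\qquad\text{on }\{\mathcal N\le M\}.\tag{6.3}$$

Combining these bounds gives

$$\mathbb G'[c\,\Omega+\Phi]\ge-\eta|c|^2+(\omega-o(1))\|\Phi\|^2,$$

and (6.1) follows.

For (6.2), Theorem 4(c) gives $\|f_M\psi-\psi\|=o(1)$ for unit vectors of bounded energy. Apply Lemma 3 with $\kappa=1/2$ to $f_M\psi$. Then use (6.3), Lemma 2(a) and (3.5). □

**7. The spectrum.** We need a local expression for the form of $H$. Let $\mathcal D$ consist of the symmetric functions

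$$\psi=\psi_0+\sum_{i<j}\psi_{ij}\log|x_i-x_j|,$$

where $\psi_0,\psi_{ij}\in C_c^\infty$, and $\psi_{ij}$ vanishes near every collision plane other than $\{x_i=x_j\}$. Applying $T+E$ shows that $\psi=w+G_\infty\xi$, where $\xi=-4\pi\binom N2^{1/2}\psi_{12}|_{x_1=x_2}$ and $w\in H^s$ for all $s<2$.

The class $\mathcal D$ is a form core. Indeed, subspaces of codimension two have zero $H^1$ capacity. So any $\xi$ can be approximated by smooth functions supported away from the other collision planes, and then $w$ can be approximated by adjusting $\psi_0$.

The expansion of the planar Green function shows that, near $\{x_1=x_2\}$ and away from the other planes,

$$\binom N2^{1/2}G_\infty\xi=-\frac\xi{4\pi}\log|x_1-x_2|+c_0\xi+K_E^\infty\xi+o(1),$$

with an absolute constant $c_0$. We also have $(T+E)[w]=\langle\psi,(T+E)w\rangle-\langle\xi,\mathcal A_\infty w\rangle$. Substituting in (5.1) gives

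$$H[\psi]=-\int\bar\psi\,\Delta\psi+4\pi\sum_{i<j}\int\delta_0(x_i-x_j)\,\bar\psi_{ij}\big(\psi_0+4\pi(\beta+c_0)\psi_{ij}\big).\tag{7.1}$$

Here the Laplacian is taken pointwise off the collision planes. The same statements hold for $H^{\rm rel}$.

Formula (7.1) has two consequences. The first is the IMS identity: for smooth symmetric $\vartheta$,

$$H[\psi]=H[\psi\cos\vartheta]+H[\psi\sin\vartheta]-\int|\nabla\vartheta|^2|\psi|^2.\tag{7.2}$$

If $\vartheta$ is a fixed smooth cutoff in $r$ and $\bar x$, then $|\nabla\vartheta|^2=O(1/N)$. We also use a translation invariant $\vartheta_N$ that equals $0$ when $\operatorname{diam}x\le\ell^3$ and $\pi/2$ when $\operatorname{diam}x\ge3\ell^3$, with

$$|\nabla\vartheta_N|^2\le o(1)\sin^2\vartheta_N+CN^{-2}.\tag{7.3}$$

To construct it, take a function of the mollified diameter that climbs to $1/N$ on a unit interval and then grows exponentially at rate $O(\ell^{-2})$.

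The second consequence is separation of variables. Write $x_i-\bar x=r\hat x_i$, where $\hat x$ lies on the sphere $\Sigma=\{\bar x=0,\ r=1\}$. Absorb the radial Jacobian into $\psi$. Since $\log|x_i-x_j|=\log|\hat x_i-\hat x_j|+\log r$, formula (7.1) becomes

$$H^{\rm rel}[\psi]=\int_0^\infty\Big(\frac{\|\partial_r\psi(r)\|^2}{Nm_2}+\frac1{r^2}\,\mathfrak s_{\sigma+\log r^2}[\psi(r)]\Big)dr\tag{7.4}$$

for $\psi$ in the core and supported away from $r=0$. The form $\mathfrak s_\sigma$ on $\Sigma$ contains the angular Laplacian, the centrifugal constant and the boundary term of (7.1). We only need to know that it is affine in $\sigma$. We restrict it to those functions of the above type on $\Sigma$ that are supported in $\{\operatorname{diam}\hat x<\ell^4\}$.

LEMMA 6. *There is a unit vector $\varphi_N$ in this class such that, for all real $\sigma$,*

$$\Big|\mathfrak s_\sigma[\varphi_N]+\frac{1+\sigma}\gamma\Big|\le C\eta(1+|\sigma|).\tag{7.5}$$

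*For each $\omega<\omega_*$, uniformly for bounded $\sigma$,*

$$\mathfrak s_\sigma\ge-\frac{1+\sigma}\gamma-C\eta+\omega\,(1-|\varphi_N\rangle\langle\varphi_N|).\tag{7.6}$$

PROOF. Fix $\delta>0$. When all $|x_i|\le\ell^5$, the sum $\sum X_\nu^2$ differs negligibly from $NW_0$, where

$$W_0=|\bar x|^2+\big(m_2(r^2-1)+|\bar x|^2\big)^2.$$

The corresponding oscillator

$$-N^{-1}\Delta_{\bar x}-(Nm_2)^{-1}\partial_r^2+\delta N\big(|\bar x|^2+4m_2^2(r-1)^2\big)$$

has ground state energy $z_\delta=2\sqrt\delta\,(1+\sqrt{m_2})$. Put $d_\delta=e(\delta)-e(0)-z_\delta$.

Let $f(\bar x,r)$ be the Gaussian ground state, cut off smoothly and symmetrically at $\ell$ standard deviations, and normalized. Since $\mathfrak s_\sigma$ is affine, (7.4) gives, for unit vectors $\varphi$,

$$\widetilde H[f\varphi]=z_\delta+O(1/N)+\tau_N\,\mathfrak s_{\sigma+\sigma_N}[\varphi].$$

Here $\tau_N=1+O(1/N)$ and $\sigma_N=O(1/N)$ do not depend on $\varphi$. Fix $\sigma_0\ge2$. By Theorem 6, there is a constant $C_0$ such that the forms

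$$\mathfrak g_\sigma=\mathfrak s_\sigma+\frac{1+\sigma}\gamma-d_\delta+C_0\eta$$

satisfy

$$\mathfrak g_\sigma\ge0,\qquad\lambda_1(\mathfrak g_\sigma)\ge\omega'-o(1)\qquad(|\sigma|\le\sigma_0),\tag{7.7}$$

where $\omega'$ is the gap in Lemma 2(b).

We next show that $\lambda_0(\mathfrak g_0)=O(\eta)$. Take $\sigma=0$ and a unit vector $\psi\in\mathcal D$ with $\widetilde H[\psi]\le\hat e+C\eta$. Since $H\ge-E$, we have $X_\nu^2[\psi]\le C$. Apply (7.2) with $\vartheta_N$. By (6.2), the outer piece has energy at least $\hat e+1/3$ per unit mass, which absorbs the first error in (7.3). By (6.1),

$$(\widetilde H-\hat e)[\psi\cos\vartheta_N]\le C\eta,\qquad\|\psi\sin\vartheta_N\|^2\le C\eta.$$

Localize once more, to $\{|\bar x|\le1,\ |\log r^2|\le1\}$, and call the result $\psi'$. By (6.1), we still have $(\widetilde H-\hat e)[\psi']\le C\eta$.

Also $\|\psi'\|\to1$. To see this, suppose $\operatorname{diam}x\le3\ell^3$ and all $|X_\nu|\le N^{1/4}$. The bound on $X_0$ puts some particle in a fixed disc. Then all $|x_i|\le\ell^5$, and so $W_0=o(1)$.

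The function $\lambda_0(\mathfrak g_\sigma)$ is concave and nonnegative on $[-2,2]$. It is therefore at least $\lambda_0(\mathfrak g_0)/2$ on $[-1,1]$. By (7.4),

$$\widetilde H[\psi']\ge\big(\lambda_*-C\eta+c\lambda_0(\mathfrak g_0)\big)\|\psi'\|^2,$$

where $\lambda_*$ is the lowest Dirichlet eigenvalue, on the region just used, of

$$-N^{-1}\Delta_{\bar x}-(Nm_2)^{-1}\partial_r^2+\delta NW_0+d_\delta r^{-2}+W(r)/\gamma.$$

The function $W_0$ has a single nondegenerate zero there. The harmonic approximation [20] gives $\lambda_*=z_\delta+d_\delta-1/\gamma+O(1/N)=\hat e+O(1/N)$. The term of order $N^{-1/2}$ vanishes because it is odd in the rescaled variables. Hence $\lambda_0(\mathfrak g_0)=O(\eta)$.

It follows that $\lambda_0(\mathfrak s_0)\to d_\delta-1/\gamma$. The left side does not involve $\delta$, so $d_\delta$ is constant. Letting $\delta\to0$ and using the continuity of $e$, we find that $d_\delta=0$.

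Choose $\varphi_N$ with $\mathfrak s_0[\varphi_N]\le\lambda_0(\mathfrak s_0)+\eta$. The affine function $\sigma\mapsto\mathfrak g_\sigma[\varphi_N]$ is nonnegative on $[-2,2]$ and is $O(\eta)$ at $0$. This proves (7.5).

Finally, take $\delta$ so large that $\omega'>\omega$. For $\varphi\perp\varphi_N$, (7.7) and the trace argument of Section 6 give $\mathfrak g_\sigma[\varphi]\ge(\omega'-o(1))\|\varphi\|^2$. By the Cauchy–Schwarz inequality,

$$\mathfrak g_\sigma[c\varphi_N+\varphi]\ge(1-\varepsilon)\mathfrak g_\sigma[\varphi]-C\varepsilon^{-1}\eta|c|^2.$$

A small fixed $\varepsilon$ gives (7.6). □

PROOF OF THEOREM 1. By scaling we may take $\sigma=0$, so that $D_N=1/\gamma$. Note that $r^{-2}(1+|\log r^2|)\le C(W(r)+2)$. For $f\in C_c^\infty(0,\infty)$, (7.4) and (7.5) give

$$\gamma H^{\rm rel}[f\varphi_N]\le\mathsf h_N[f]+C\eta\,(\mathsf h_N+2)[f].$$

Since $\lambda_j(\mathsf h_N)\le0$, the upper bound follows from the min–max principle.

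For the lower bound, choose $\omega<\omega_*$ with $e^{-\gamma\omega}<\theta$. Suppose first that $\psi$ vanishes on $\mathcal G$. Multiply it by a slowly varying function of $\bar x$, and apply Theorem 5 and Theorem 4(b) with $\kappa=\omega$. This gives

$$\gamma H^{\rm rel}[\psi]\ge-(e^{-\gamma\omega}+o(1))\|\psi\|^2.\tag{7.8}$$

Now let $\psi$ be any function in the core. Localize it with $\vartheta_N$, and then with a cutoff in $r$ that equals $1$ on $I$ and has compact support in $(0,\infty)$. Both outer pieces satisfy (7.8). The margin $\theta-e^{-\gamma\omega}$ absorbs the first error in (7.3).

Write the inner piece as $f(r)\varphi_N+\psi^\perp(r)$, with $\psi^\perp(r)\perp\varphi_N$. By (7.4), (7.6) and (4.7), its $\gamma H^{\rm rel}$-energy is at least

$$\mathsf h_N[f]-e^{-\gamma\omega}\|\psi^\perp\|^2-C\eta\|\psi\|^2.$$

Adding the pieces, we get

$$(\gamma H^{\rm rel}+\theta)[\psi]\ge(\mathsf h_N+\theta)[f]-C\eta\|\psi\|^2.$$

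The map $\psi\mapsto f$ is a linear contraction. Requiring $f$ to be orthogonal to the first $j$ eigenfunctions of $\mathsf h_N$ imposes $j$ linear conditions on $\psi$. The min–max principle gives the lower bound in (1.5). □

PROOF OF THEOREMS 2 AND 3. The potential $W$ has a single critical point, with $W(1)=-1$ and $W''(1)=4$. It tends to $+\infty$ at $0$ and to $0$ at infinity. For such a well, the Bohr–Sommerfeld rule [11] states that

$$\frac1\pi\int\big(\lambda_j(\mathsf h_N)-W(r)\big)_+^{1/2}dr=(j+\tfrac12)\hbar+O(\hbar^2),\tag{7.9}$$

uniformly for the levels below any fixed negative number. In particular, consecutive levels there are separated by at least $c\hbar$, which is much larger than $\eta$.

Apply Theorem 1 with a slightly smaller $\theta$. Letting $j\to\infty$ in (1.5) shows that the spectrum of $H^{\rm rel}$ below $-\theta D_N$ is discrete. Simplicity and (1.7) then follow from (1.5) and (7.9).

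The operator $H^{\rm rel}$ commutes with complex conjugation and with rotations. A simple eigenvalue thus gives a one-dimensional real representation of the rotation group, and such a representation is trivial. This proves Theorem 3.

For fixed $j$, (7.9) gives $\lambda_j(\mathsf h_N)=-1+(2j+1)\sqrt2\,\hbar+O(\hbar^2)$. Since $\sqrt2\,\hbar=c_2/\sqrt N$, substituting in (1.5) and taking logarithms proves Theorem 2. □
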